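\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\mcg}{\mathcal{M}}
\newcommand{\Hcob}{\mathcal{H}}
\newcommand{\Rep}{\mathcal{R}}
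\newcommand{\cO}{\mathcal{O}}
\newcommand{\st}{\mathsf{t}}

\title[Rigidity under homology cobordism]{Rigidity of pseudo-Anosov mapping classes under homology cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 57K20; Secondary 57K10, 57N70, 20E18, 14M35}
\keywords{Mapping class group; homology cobordism; link concordance; fibered $3$-manifold; character variety; pro-$p$ completion.}

\begin{document}

\begin{abstract}
We prove that two fibered hyperbolic $3$-manifolds whose monodromies are unipotent modulo a prime $p$
(for instance, belong to the Torelli group) are homeomorphic as soon as they are homology cobordant over the circle.
In particular, topological concordance implies isotopy for fibered hyperbolic links whose Alexander polynomials are powers of $t-1$ modulo $p$.
We also show that pseudo-Anosov braids whose closures are concordant in the solid torus are conjugate.
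For the group of homology cobordisms of a surface, we obtain a criterion to recognize mapping classes:
an element which conjugates one pseudo-Anosov class into the mapping class group acts on all the nilpotent quotients as a single mapping class.
The proofs turn the action on the pro-$p$ completion of the fundamental group into an algebraic correspondence between character varieties.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Consider a compact oriented surface $\Sigma$, connected and with connected non-empty boundary, and denote its fundamental group by $\pi$.
The mapping class group $\mcg$ of $\Sigma$ acts faithfully on $\pi$,
and the theory of Johnson and Morita examines this action one nilpotent quotient at a time.
These quotients are also acted upon by a much larger group.
A \emph{homology cobordism} over $\Sigma$ is a $3$-dimensional cobordism $M$ from $\Sigma$ to itself
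whose two boundary inclusions $m_\pm:\Sigma\to M$ are isomorphisms in homology.
Up to $4$-dimensional homology cobordism, such manifolds form a group $\Hcob$, which contains $\mcg$ \cite{GL,Levine}.
By a theorem of Stallings \cite{Stallings}, the action of $\mcg$ on each nilpotent quotient of $\pi$ extends to $\Hcob$.

The difference between the two groups has been measured by many invariants.
All the Johnson homomorphisms of $\Hcob$ are surjective \cite{GL},
whereas those of $\mcg$ are constrained by Morita's traces \cite{Morita93}
and by further obstructions (see \cite{NW} for recent progress).
Reidemeister torsion gives infinitely many homomorphisms $\Hcob\to \Z/2\Z$ \cite{CFK}.
Massuyeau and Sakasai \cite{MaSa}, simplifying a construction of Morita \cite{Morita08},
derived from the action on the Malcev completion of $\pi$ a non-trivial homomorphism $\Hcob\to\Q$ that vanishes on $\mcg$.
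The underlying problem, which they emphasize, is to recognize the elements of $\mcg$ inside $\Hcob$.
The invariants that we have listed give necessary conditions.
Here we look for sufficient conditions, and we ask how much of a mapping class is remembered by homology cobordism.

Once the cobordisms are closed up, this becomes a classical question about fibered $3$-manifolds and fibered links:
what does concordance remember of the monodromy?
Strong answers are known for \emph{ribbon} concordance, by the works of Gordon \cite{Gordon}, Casson and Gordon \cite{CG} and Miyazaki \cite{Miyazaki};
see also \cite{Agol22,BHS} for recent results.
They rely on the surjectivity of a map between fundamental groups, which may fail for a general concordance.
Accordingly, statements of the form ``concordant fibered knots are isotopic'' have usually been conditional on the slice-ribbon conjecture \cite{Baker,AT}.
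Hyperbolicity alone does not help, since every link is concordant to a hyperbolic one \cite{Myers}.

In this paper, we prove rigidity statements which need no ribbon hypothesis and which hold in the topological category.
The first one is the following (Theorem \ref{thm:fibered}).
\begin{quote}
\emph{Let $N_+$ and $N_-$ be fibered $3$-manifolds whose monodromies act unipotently on the homology of the fibers modulo a prime $p$,
and assume that $N_+$ is hyperbolic.
If $N_+$ and $N_-$ are $\F_p$-homology cobordant over the circle, then they are homeomorphic and their monodromies are conjugate.}
\end{quote}
Here ``over the circle'' means that the two fibration classes extend to a common cohomology class of the cobordism.
The hypothesis on the monodromies holds for the Torelli group and for some power of any mapping class.
By \cite{Agol13}, it holds for a finite cover of any closed hyperbolic $3$-manifold.
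It can be dropped if the cobordism is a homology cobordism with coefficients in $\F_p[t^{\pm1}]$.

We apply this to concordance.
Two fibered hyperbolic links in $S^3$, whose Alexander polynomials are powers of $t-1$ modulo $p$,
are concordant only if they are isotopic (Corollary \ref{cor:links}).
Two pseudo-Anosov braids whose closures are concordant in the solid torus are conjugate (Corollary \ref{cor:braids}).
For two hyperbolic fibered knots with irreducible Alexander polynomials,
the homotopy ribbon hypothesis of Miyazaki's theorem can be weakened to a condition on rational Alexander modules (Corollary \ref{cor:knots}).

Going back to the group $\Hcob$, we obtain a recognition criterion (Theorem \ref{thm:recognition}).
Denote by $\Hcob[\infty]$ the subgroup that acts trivially on all the nilpotent quotients of $\pi$, and fix any pseudo-Anosov class $f\in\mcg$.
Then, for every $M\in\Hcob$,
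$$
M\in \mcg\cdot\Hcob[\infty] \quad\Longleftrightarrow\quad MfM^{-1}\in \mcg\cdot\Hcob[\infty].
$$
In particular, pseudo-Anosov classes that are conjugate in $\Hcob$ are conjugate in $\mcg$.

All these results come from one theorem on pro-$p$ completions of surface groups (Theorem \ref{thm:main}), whose proof runs as follows.
In each of the above situations, Stallings' theorem provides an isomorphism of pro-$p$ completions which intertwines two mapping classes.
It induces a map between the formal neighborhoods of the trivial representation in two $\SL_2$-representation varieties.
A priori this map is transcendental. But the two surfaces cobound a compact $3$-manifold, and Poincar\'e duality forces the map to be algebraic on characters.
Its branch locus and its poles are then hypersurfaces which are invariant under a pseudo-Anosov class, and no such hypersurface exists.
Thus we get an isomorphism of character varieties, which is geometric by a theorem of March\'e and Simon \cite{MarcheSimon}.
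Finally, we repeat the argument in a tower of finite covers.

Several ideas are borrowed.
Stallings' theorem was applied to fibers of knots in \cite{Gordon,CG}, and representation varieties were applied to ribbon concordance in \cite{Gordon,Agol22}.
Unipotent monodromies modulo $p$ appear in the study of residual properties of $3$-manifold groups \cite{AF,Koberda}.
The absence of invariant hypersurfaces is an analogue of a result of Cantat and Loray on cubic surfaces \cite{CL},
and we deduce it from the basis of multicurves, in the spirit of Charles and March\'e \cite{CM}.\\

\noindent
{\bf Organization of the paper.}
Section \ref{sec:characters} collects known facts on character varieties of closed surfaces.
In Section \ref{sec:pA}, we show that the action of a pseudo-Anosov class on the algebra of characters has no finitely generated algebraic extension.
Section \ref{sec:pro-p} relates this algebra to pro-$p$ completions and to $3$-dimensional cobordisms.
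The rigidity theorem is proved in Section \ref{sec:rigidity}.
It is applied to the group $\Hcob$ in Section \ref{sec:H}, and to fibered manifolds, links and braids in Section \ref{sec:fibered}.
Appendix \ref{sec:appendix} deals with the fundamental group and the Picard group of the variety of irreducible characters.\\

\noindent
{\bf Notation and conventions.}
We fix a prime $p$ and a field embedding $\Q_p\hookrightarrow\C$.
Surfaces are compact, connected and oriented.
Unless otherwise specified, isotopies of surfaces need not fix the boundary,
and ``pseudo-Anosov'' means isotopic to a pseudo-Anosov homeomorphism, the boundary components being regarded as punctures.
Four-manifolds are topological and concordances are locally flat, so that our results also hold in the smooth category.
Surface groups are residually finite $p$-groups, and we view them as subgroups of their pro-$p$ completions.
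The lower central series of a group $G$ is denoted by $(\Gamma_kG)_{k\geq 1}$, and its lower $p$-central series by $(\Gamma^p_kG)_{k\geq1}$.
We use the following form of Stallings' theorem \cite{Stallings}:
a map of connected spaces which is an isomorphism on $H_*(-;\F_p)$ induces isomorphisms on all the quotients $\pi_1/\Gamma_k^p\pi_1$.

\section{Character varieties of closed surfaces}\label{sec:characters}

This section is a review. Throughout, $S$ is a closed surface of genus $g\geq 3$ and $\pi:=\pi_1(S)$.

\subsection{Representations and characters}\label{subsec:rep}

The affine scheme $\Rep:=\Hom(\pi,\SL_2)$ over $\C$ is an irreducible normal variety.
Indeed, it is cut out of $\SL_2^{2g}$ by three equations.
Their differentials are independent, except at the representations that fix a non-zero vector of $\mathfrak{sl}_2$,
and these form a subset of dimension at most $2g+2$.
Hence $\Rep$ is a complete intersection of dimension $6g-3$ which is regular in codimension one, so that it is normal.
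It is connected by \cite{Goldman88}.

The \emph{algebra of characters} $A:=A(\pi)$ is the algebra of conjugation-invariant regular functions on $\Rep$.
It is a finitely generated normal domain of dimension $6g-6$, generated by the functions
$$
t_\gamma:\rho\longmapsto \tr\rho(\gamma),\qquad \gamma\in\pi.
$$
The group $\Out(\pi)$ acts on $A$ by $f(t_\gamma):=t_{f(\gamma)}$.
Let $X$ be the affine variety defined by $A$, and let $X^\circ\subset X$ be the open set of irreducible characters.
It is smooth, and its tangent space at the character of $\rho$ is $H^1(S;\ad\rho)$ \cite{Goldman84}.
Since $X$ is normal and $X\setminus X^\circ$ has dimension $2g$, the regular functions on $X^\circ$ are the elements of $A$.
The proof of the next proposition is postponed to Appendix \ref{sec:appendix}.

\begin{proposition}\label{prop:topology}
The variety $X^\circ$ is simply connected, its invertible regular functions are constant, and its Picard group is a torsion group.
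\end{proposition}

\subsection{Multicurves and automorphisms}

A \emph{multicurve} is an isotopy class of closed unoriented $1$-submanifolds of $S$ without null-homotopic component; it may be empty.
To a multicurve $m$ we associate the product $t_m\in A$ of the functions $t_\gamma$ over its components.

\begin{theorem}[See \cite{PS,CM}]\label{thm:basis}
The functions $t_m$, where $m$ runs over all multicurves, form a basis of the vector space $A$.
\end{theorem}

\begin{theorem}[March\'e--Simon \cite{MarcheSimon}]\label{thm:MS}
Every automorphism of the $\C$-algebra $A$ has the form $t_\gamma\mapsto\varepsilon(\gamma)\,t_{h(\gamma)}$,
for some $h\in\Aut(\pi)$ and some homomorphism $\varepsilon:\pi\to\{\pm1\}$.
\end{theorem}

\begin{lemma}\label{lem:faithful}
Let $h\in\Aut(\pi)$. If $t_{h(\gamma)}=t_\gamma$ for all $\gamma$ in a subgroup of finite index, then $h$ is inner.
\end{lemma}

\begin{proof}
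The holonomy of a hyperbolic structure on $S$ lifts to $\SL_2(\R)$, and the trace of $\gamma$ determines its translation length $\ell(\gamma)$.
Since $\ell(\gamma^n)=|n|\,\ell(\gamma)$, we have $\ell(h(\gamma))=\ell(\gamma)$ for all $\gamma\in\pi$ and all hyperbolic structures.
So $h$ acts trivially on the Teichm\"uller space, on which $\Out(\pi)$ acts faithfully since $g\geq3$ \cite{FM}.
\end{proof}

\section{Pseudo-Anosov automorphisms of the algebra of characters}\label{sec:pA}

We keep the notations of Section \ref{sec:characters}.
An automorphism $f$ of $\pi$ has \emph{no periodic curve} if no positive power of $f$ fixes the isotopy class of an essential simple closed curve.
This is the case if $f$ is induced by a pseudo-Anosov homeomorphism.

\begin{lemma}\label{lem:divisors}
Assume that $f\in\Aut(\pi)$ has no periodic curve.

\noindent
$(1)$ If $u\in A$ satisfies $f^n(u)\in\C u$ for some $n\geq1$, then $u$ is constant.

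\noindent
$(2)$ No non-empty finite set of prime divisors of $X^\circ$ is preserved by $f$.
\end{lemma}

\begin{proof}
(1) The automorphism $f$ permutes the basis given by Theorem \ref{thm:basis}.
Hence $f^n$ permutes the finite set of multicurves that occur in $u$.
The components of these multicurves are periodic, so that only the empty multicurve can occur.

(2) Let $D$ be the sum of the divisors in such a set.
By Proposition \ref{prop:topology}, a positive multiple of $D$ is the divisor of a rational function $u$.
This function is regular on $X^\circ$, so that $u\in A$, and it is not constant.
Since $D$ is invariant, $f(u)/u$ is invertible on $X^\circ$, and it is therefore constant. This contradicts (1).
\end{proof}

\begin{theorem}\label{thm:extension}
Assume that $f\in\Aut(\pi)$ has no periodic curve.
Let $B$ be a finitely generated $\C$-algebra which is a domain, which contains $A$ and which is algebraic over $A$.
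If the automorphism $f$ of $A$ extends to an automorphism of $B$, then $B=A$.
\end{theorem}

\begin{proof}
The field of fractions $K$ of $B$ is a finite extension of $\C(X)$, and the extension of $f$ acts on $K$.
Hence the prime divisors of $X^\circ$ that ramify in $K$ form a finite set which is preserved by $f$.
This set is empty by Lemma \ref{lem:divisors}.
By the purity of the branch locus \cite[Exp.~X, 3.1]{SGA1}, the normalization of the smooth variety $X^\circ$ in $K$ is a connected finite \'etale cover of $X^\circ$.
Since $X^\circ$ is simply connected, we obtain $K=\C(X)$.

Consider now the set of prime divisors of $X^\circ$ along which some element of $B$ has a pole.
It is finite since $B$ is finitely generated, and it is preserved by $f$ since $B$ is.
So it is empty, and the elements of $B$ are regular on $X^\circ$. We conclude that $B\subset A$.
\end{proof}

\section{Pro-$p$ completions and cobordisms}\label{sec:pro-p}

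We now explain how an isomorphism of pro-$p$ completions, when it is carried by a $3$-manifold,
produces an extension $B$ to which Theorem \ref{thm:extension} applies.

\subsection{Deformations of the trivial representation}

The formal neighborhood of the trivial representation of a group only depends on its pro-$p$ completion, in the following sense.

\begin{lemma}\label{lem:deformation}
To each pro-$p$ completion $P$ of a finitely generated group, one can associate a complete local $\C$-algebra $\cO(P)$
and a homomorphism $\rho_P:P\to\SL_2(\cO(P))$, trivial modulo the maximal ideal, with the following properties:
\begin{itemize}
\item[(i)] a continuous homomorphism $\theta:P\to P'$ induces, in a functorial way,
an algebra map $\theta_*:\cO(P)\to\cO(P')$ such that $\theta_*\circ\rho_P=\rho_{P'}\circ\theta$;
\item[(ii)] for any finitely generated group $\pi$ and any pro-$p$ completion map $\pi\to P$,
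the restriction of $\rho_P$ to $\pi$ identifies $\cO(P)$ with the completed local ring of the complex scheme $\Hom(\pi,\SL_2)$ at the trivial representation.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E$ be a finite-dimensional commutative local $\Q_p$-algebra with residue field $\Q_p$ and maximal ideal $\mathfrak n$.
Let $G(E)$ be the kernel of $\SL_2(E)\to\SL_2(\Q_p)$, with its $p$-adic topology.
Finitely many elements of $\mathfrak n$ generate a non-unital $\Z_p$-algebra $J$ which is nilpotent, and finitely generated as a module.
The elements of $G(E)$ that are congruent to the identity modulo $J$ form a pro-$p$ group.
Hence, for $\pi\to P$ as in (ii), any homomorphism $\pi\to G(E)$ extends uniquely to a continuous homomorphism $P\to G(E)$.

Therefore the functor $E\mapsto\Hom_{\rm cont}(P,G(E))$, which only depends on $P$,
is pro-represented by the completed local ring $(\cO_p,\mathfrak m)$ of the $\Q_p$-scheme $\Hom(\pi,\SL_2)$ at the trivial representation.
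We set $\cO(P):=\varprojlim_n(\cO_p/\mathfrak m^n)\otimes_{\Q_p}\C$, and we define $\rho_P$ from the universal homomorphism.
Then (i) follows from the universal property, and (ii) follows by extension of scalars.
\end{proof}

For $x\in P$, we set $\st(x):=\tr\rho_P(x)\in\cO(P)$.
This element only depends on the conjugacy class of $x$, it is congruent to $2$ modulo the maximal ideal, and $\theta_*\st(x)=\st(\theta(x))$.

Assume that $P$ is the pro-$p$ completion of the fundamental group $\pi$ of a closed surface of genus at least $3$.
A normal variety is analytically irreducible at each of its points, by Zariski's theorem.
So Section \ref{subsec:rep} shows that \emph{$\cO(P)$ is a domain}, and Krull's intersection theorem shows that the algebra map
\begin{equation}\label{eq:injective}
A(\pi)\longrightarrow\cO(P),\quad t_\gamma\longmapsto\st(\gamma)
\end{equation}
is \emph{injective}.

\subsection{Pro-$p$ cobordisms}

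Let $\Sigma_+$ and $\Sigma_-$ be surfaces, with fundamental groups $\pi_+$ and $\pi_-$.
A \emph{cobordism} between them is a compact connected oriented $3$-manifold $R$ such that
$$
\partial R=\Sigma_+\cup\big(\partial\Sigma_+\times[-1,1]\big)\cup(-\Sigma_-).
$$
The middle piece, which is empty if the surfaces are closed, is the \emph{vertical boundary}.
We choose a path in $R$ between the base points of $\Sigma_+$ and $\Sigma_-$.

A \emph{pro-$p$ cobordism} is a triple $(R,P,\varphi)$, where $R$ is a cobordism, $P$ is a pro-$p$ group
and $\varphi:\pi_1(R)\to P$ is a homomorphism such that each of the two compositions
$$
\pi_\pm\longrightarrow\pi_1(R)\stackrel{\varphi}{\longrightarrow}P
$$
is a pro-$p$ completion map. We stress that there is no assumption on the homology of $R$.
We regard $\pi_+$ and $\pi_-$ as dense subgroups of $P$.
The two surfaces have the same first Betti number and the same number of boundary components, so that they are homeomorphic.

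A pair $(f_+,f_-)\in\Aut(\pi_+)\times\Aut(\pi_-)$ is \emph{matched} if the continuous extensions of $f_+$ and $f_-$ to $P$ differ by an inner automorphism of $P$.
This only depends on the outer classes of $f_\pm$, and so it makes sense for homeomorphisms of $\Sigma_\pm$.

\subsection{The case of closed surfaces}

In this subsection, $(R,P,\varphi)$ is a pro-$p$ cobordism between closed surfaces of genus $g\geq3$.
Using \eqref{eq:injective}, we view $A_\pm:=A(\pi_\pm)$ as subalgebras of the domain $\cO(P)$.
Let $B\subset\cO(P)$ be the subalgebra generated by $A_+$ and $A_-$.
The next lemma is the only place where the compactness and the dimension of $R$ play a role.

\begin{lemma}\label{lem:algebraic}
The algebra $B$ is algebraic over $A_+$ and over $A_-$.
\end{lemma}

\begin{proof}
Since $A_\pm$ has dimension $6g-6$, it suffices to prove that $\dim B\leq6g-6$.
The matrix entries of the representation $\rho_P\circ\varphi$ of $\pi_1(R)$ generate a finitely generated subalgebra of the domain $\cO(P)$.
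It is the algebra of functions of an irreducible closed subvariety $Y\subset\Hom(\pi_1(R),\SL_2)$.
Let $X_\pm$ be the character variety of $\Sigma_\pm$, and let
$$
r:Y\longrightarrow X_+\times X_-
$$
be the restriction to the boundary. Then $B$ is the algebra of functions of the closure of $r(Y)$.

Both components of $r$ are dominant, since $A_\pm\to B$ is injective.
Hence a general point $\rho\in Y$ restricts to irreducible representations of $\pi_+$ and $\pi_-$.
By generic smoothness, the rank of the differential of $r$ at such a general point is $\dim B$.
A tangent vector to $Y$ at $\rho$ is a $1$-cocycle of $\pi_1(R)$ with values in $\ad\rho$.
So the image of the differential is contained in the image of
$$
H^1(R;\ad\rho)\longrightarrow H^1(\partial R;\ad\rho)=H^1(\Sigma_+;\ad\rho)\oplus H^1(\Sigma_-;\ad\rho).
$$
The local system $\ad\rho$ is self-dual. By Poincar\'e--Lefschetz duality, this image has half the dimension of the target, namely $6g-6$.
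\end{proof}

\begin{proposition}\label{prop:closed}
Assume that there is a matched pair $(f_+,f_-)$ such that $f_+$ has no periodic curve.
Then there is an isomorphism $h:\pi_+\to\pi_-$ such that
\begin{equation}\label{eq:traces}
\st(h(\gamma))=\st(\gamma)\quad\hbox{for all }\gamma\in\pi_+.
\end{equation}
Moreover, for any matched pair $(u_+,u_-)$, the automorphisms $hu_+h^{-1}$ and $u_-$ differ by an inner automorphism of $\pi_-$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the automorphism of $\cO(P)$ induced by $f_+$.
Since the pair is matched, we have $\sigma(\st(x))=\st(f_+(x))=\st(f_-(x))$ for all $x\in P$.
Hence $\sigma$ preserves $A_\pm$, where it acts as $f_\pm$, and it restricts to an automorphism of $B$.
By Lemma \ref{lem:algebraic} and Theorem \ref{thm:extension}, we have $B=A_+$, that is $A_-\subset A_+$.

If $f_-$ had a periodic curve $c$, the non-constant element $t_c\in A_-\subset A_+$ would be fixed by a positive power of $\sigma$,
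and this would contradict Lemma \ref{lem:divisors}\,(1) for $f_+$.
So we can exchange the roles of the two surfaces, and we obtain $A_+=A_-$.

By Theorem \ref{thm:MS}, there are an isomorphism $h:\pi_+\to\pi_-$ and a homomorphism $\varepsilon:\pi_+\to\{\pm1\}$
such that $\st(\gamma)=\varepsilon(\gamma)\,\st(h(\gamma))$ for all $\gamma \in \pi_+$.
Reducing modulo the maximal ideal, we get $\varepsilon=1$. This proves \eqref{eq:traces}.

Finally, let $(u_+,u_-)$ be matched. For all $\gamma\in\pi_+$, we have
$$
\st(u_-h(\gamma))=\st(u_+h(\gamma))=(u_+)_*\,\st(h(\gamma))=(u_+)_*\,\st(\gamma)=\st(u_+(\gamma))=\st(hu_+(\gamma)).
$$
We conclude by the injectivity of \eqref{eq:injective} and Lemma \ref{lem:faithful}.
\end{proof}

\section{The rigidity theorem}\label{sec:rigidity}

Proposition \ref{prop:closed} only sees the $2$-dimensional representations of $P$.
In this section, we apply it to finite covers in order to see the whole group $P$, and in order to allow surfaces with boundary.

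\subsection{Statement}

We shall prove the following.

\begin{theorem}\label{thm:main}
Let $(R,P,\varphi)$ be a pro-$p$ cobordism between surfaces $\Sigma_\pm$ of negative Euler characteristic.
Let $(f_+,f_-)$ be a matched pair of orientation-preserving homeomorphisms, and assume that $f_+$ is pseudo-Anosov.
Then there is an orientation-preserving homeomorphism $h:\Sigma_+\to\Sigma_-$ with the following properties:
\begin{itemize}
\item[(i)] there is a $w\in P$ such that $h_*(\gamma)=w\gamma w^{-1}$ for all $\gamma\in\pi_+$;
\item[(ii)] $h\circ f_+$ is isotopic to $f_-\circ h$;
\item[(iii)] $h$ maps each component of $\partial\Sigma_+$ to the component of $\partial\Sigma_-$ to which it is joined by the vertical boundary.
\end{itemize}
\end{theorem}

We will need the Dehn--Nielsen--Baer theorem for orbifolds, in the following form \cite{Macbeath,MH}.
Suppose that each boundary component of $\Sigma_\pm$ is capped by a disk with one cone point, of order at least $2$,
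and that the resulting closed orbifolds are hyperbolic. Let $\Lambda_\pm$ be their fundamental groups.
Then \emph{any isomorphism $\Lambda_+\to\Lambda_-$ is induced, up to an inner automorphism, by a homeomorphism $\Sigma_+\to\Sigma_-$,
and this homeomorphism is unique up to isotopy.}

\subsection{A tower of closed surfaces}\label{subsec:tower}

Let $U_0:=P$ and let $U_{k+1}$ be the Frattini subgroup of $U_k$.
The subgroups $U_k$ are open and characteristic, and their intersection is trivial. We set $D_k:=P/U_k$.

Let $\zeta_{1,\pm},\dots,\zeta_{b,\pm}\in\pi_\pm$ represent the oriented boundary components of $\Sigma_\pm$, with $b \geq 0$.
We number them according to the vertical boundary, so that $\zeta_{i,+}$ and $\zeta_{i,-}$ are conjugate in $P$.
Let $e_i(k)$ be their common order in $D_k$, and let $\Lambda_{k,\pm}$ be the quotient of $\pi_\pm$ by the relations $\zeta_{i,\pm}^{e_i(k)}=1$.
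There is a short exact sequence
\begin{equation}\label{eq:extension}
1\longrightarrow\pi_{k,\pm}\longrightarrow\Lambda_{k,\pm}\longrightarrow D_k\longrightarrow1.
\end{equation}
Here $\pi_{k,\pm}$ is the fundamental group of the closed surface $S_{k,\pm}$
that is obtained from the connected $D_k$-cover of $\Sigma_\pm$ by capping its boundary with disks. We have
$$
\chi(S_{k,\pm})=|D_k|\,\Big(\chi(\Sigma_\pm)+\sum_{i=1}^b\frac1{e_i(k)}\Big),
$$
and the integers $|D_k|$ and $e_i(k)$ tend to infinity with $k$.
From now on, we assume that $k$ is large enough for $S_{k,\pm}$ to have genus at least $3$ and for all the $e_i(k)$ to be at least $2$.
Then $\Lambda_{k,\pm}$ is a cocompact Fuchsian group, in which the centralizer of $\pi_{k,\pm}$ is trivial.
In particular,
\begin{equation}\label{eq:inner}
\hbox{\emph{an automorphism of $\Lambda_{k,\pm}$ that is inner on $\pi_{k,\pm}$ is inner.}}
\end{equation}

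Let $P_k$ be the quotient of $U_k$ by the closed normal subgroup of $P$ generated by the elements $\zeta_{i,\pm}^{e_i(k)}$.
This subgroup does not depend on the sign.
Since $U_k$ is the pro-$p$ completion of $\pi_\pm\cap U_k$, the group $P_k$ is the pro-$p$ completion of both $\pi_{k,+}$ and $\pi_{k,-}$.
Let $R_k$ be obtained from the $D_k$-cover of $R$ by gluing a copy of $D^2\times[-1,1]$ along each annulus of the vertical boundary.
The map $\varphi$ induces a homomorphism $\pi_1(R_k)\to P_k$, and we get a pro-$p$ cobordism between $S_{k,+}$ and $S_{k,-}$.

\begin{lemma}\label{lem:level}
There is an isomorphism $\eta_k:\pi_+\to\pi_-$, induced by a homeomorphism $h_k:\Sigma_+\to\Sigma_-$, with the following properties:
\begin{itemize}
\item[(a)] $\eta_k(\gamma)\equiv\gamma$ modulo $U_k$ for all $\gamma\in\pi_+$;
\item[(b)] $\st(\eta_k(\gamma))=\st(\gamma)$ in $\cO(P_k)$ for all $\gamma\in\pi_+\cap U_k$;
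\item[(c)] $h_k\circ f_+$ is isotopic to $f_-\circ h_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose automorphisms of $\pi_\pm$ that represent $f_\pm$.
Their extensions to $P$ differ by the conjugation by some $x\in P$.
Since $\pi_-$ surjects onto $D_k$, we can change the representative of $f_-$ so that $x\in U_k$.
The two automorphisms then induce a matched pair $(\tilde f_+,\tilde f_-)$ of automorphisms of $\pi_{k,\pm}$.
The first one comes from a lift to $S_{k,+}$ of a pseudo-Anosov representative of $f_+$.
The invariant foliations have at least one prong at each puncture, and so their lifts have at least $e_i(k)\geq2$ prongs at each center of a capping disk.
Hence the lift is pseudo-Anosov on the closed surface $S_{k,+}$, and $\tilde f_+$ has no periodic curve.

Proposition \ref{prop:closed} gives an isomorphism $\tilde h:\pi_{k,+}\to\pi_{k,-}$ which satisfies \eqref{eq:traces}.
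Let $d\in D_k$, and let $x_\pm\in\pi_\pm$ be lifts of $d$.
Since $x_+x_-^{-1}\in U_k$, the conjugations by $x_+$ and $x_-$ form a matched pair of automorphisms of $\pi_{k,\pm}$.
So $\tilde h$ intertwines the outer actions of $D_k$ on $\pi_{k,+}$ and $\pi_{k,-}$.
An extension with centerless kernel is determined by its outer action.
Therefore $\tilde h$ extends to an isomorphism $\Lambda_{k,+}\to\Lambda_{k,-}$ that induces the identity of $D_k$ in \eqref{eq:extension}.
This isomorphism is induced by a homeomorphism $h_k$.
For a suitable path between the base points, $h_k$ induces an isomorphism $\eta_k:\pi_+\to\pi_-$ that lifts it.
Then (a) and (b) hold.

By Proposition \ref{prop:closed} again, $\tilde f_-^{-1}\tilde h\tilde f_+\tilde h^{-1}$ is inner.
By \eqref{eq:inner}, the homeomorphism $f_-^{-1}h_kf_+h_k^{-1}$ induces an inner automorphism of $\Lambda_{k,-}$.
So it is isotopic to the identity, which proves (c).
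\end{proof}

\begin{lemma}\label{lem:independent}
The homeomorphisms $h_k$ and $h_{k+1}$ are isotopic.
\end{lemma}

\begin{proof}
Both $\eta_k$ and $\eta_{k+1}$ preserve the peripheral structures and commute with the projections to $D_k$.
Hence they induce isomorphisms $\Lambda_{k,+}\to\Lambda_{k,-}$, which restrict to isomorphisms $a,a':\pi_{k,+}\to\pi_{k,-}$ respectively.

Since $e_i(k)$ divides $e_i(k+1)$, the inclusion $U_{k+1}\subset U_k$ induces a continuous homomorphism $P_{k+1}\to P_k$.
Apply the resulting map $\cO(P_{k+1})\to\cO(P_k)$ to property (b) of $\eta_{k+1}$, and compare with property (b) of $\eta_k$. We get
$$
\st(\eta_{k+1}(\gamma))=\st(\gamma)=\st(\eta_k(\gamma))\ \in\cO(P_k)\quad\hbox{for all }\gamma\in\pi_+\cap U_{k+1}.
$$
By the injectivity of \eqref{eq:injective}, we have $t_{a'(\gamma)}=t_{a(\gamma)}$ for all $\gamma$ in a finite-index subgroup of $\pi_{k,+}$.
So $a'a^{-1}$ is inner by Lemma \ref{lem:faithful}.
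By \eqref{eq:inner}, the homeomorphisms $h_k$ and $h_{k+1}$ induce the same isomorphism $\Lambda_{k,+}\to\Lambda_{k,-}$ up to an inner automorphism.
Hence they are isotopic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $h$ be a representative of the common isotopy class of the $h_k$. Property (ii) is given by Lemma \ref{lem:level}\,(c).
By Lemma \ref{lem:level}\,(a), the set
$$
\big\{w\in P\ :\ h_*(\gamma)\equiv w\gamma w^{-1}\hbox{ modulo }U_k\hbox{ for all }\gamma\in\pi_+\big\}
$$
is non-empty for all large $k$. These sets are closed and decreasing, so that they have a common element by compactness. This proves (i).

Assume that the surfaces have non-empty boundary.
The element $h_*(\zeta_{i,+})$ is conjugate in $\pi_-$ to $\zeta_{j,-}^{\epsilon}$ for some $j$, where $\epsilon=\pm1$ is the degree of $h$.
By (i), it is conjugate in $P$ to $\zeta_{i,-}$.
Two elements of a free group which are conjugate in its pro-$p$ completion are conjugate \cite[Proposition I.4.8]{LS}.
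Since $\chi(\Sigma_-)<0$, we deduce that $j=i$ and $\epsilon=1$. This proves (iii), and it shows that $h$ preserves the orientation.

Assume now that the surfaces are closed. Two continuous homomorphisms $u,v:P\to\Z_p$ define classes in $H^1(R;\Z_p)$,
whose cup product takes the same value on $\Sigma_+$ and on $\Sigma_-$. This value is non-zero for a suitable choice of $u,v$.
By (i), the map $h^*$ sends the restrictions of $u,v$ to $\Sigma_-$ to their restrictions to $\Sigma_+$. Hence $h$ has degree $1$. \qed

\subsection{Centralizers of boundary curves}

To control the twisting along the boundary in the applications, we will use the following standard fact.

\begin{lemma}\label{lem:centralizer}
Let $\Sigma$ be a surface with non-empty boundary and $\chi(\Sigma)<0$, and let $P$ be the pro-$p$ completion of $\pi_1(\Sigma)$.
Then $P$ has trivial center, and the centralizer in $P$ of a boundary element $\zeta$ is $\{\zeta^s:s\in\Z_p\}$.
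\end{lemma}

\begin{proof}
The group $P$ is a free pro-$p$ group of rank at least $2$.
Its closed subgroups are free, and a free pro-$p$ group with non-trivial center is procyclic \cite{RZ}.
So $P$ has trivial center, and the centralizer of $\zeta$ is procyclic.
The quotients $\Gamma_jP/\Gamma_{j+1}P$ are free $\Z_p$-modules.
The leading term of $\zeta$, which lies in degree $2$ if $\partial\Sigma$ is connected and in degree $1$ otherwise, is not divisible by $p$.
Hence $\zeta$ is not a $p$-th power, and it generates its centralizer topologically.
\end{proof}

\section{Applications to the group of homology cobordisms}\label{sec:H}

In this section, $\Sigma$ has genus $g\geq1$ and one boundary component $\zeta\in\pi:=\pi_1(\Sigma)$.
The elements of $\mcg$ fix the boundary pointwise, and $\Hcob$ may be either the smooth or the topological version of the group of homology cobordisms.
We denote by $\widehat\pi$ the pro-$p$ completion of $\pi$.

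\subsection{The action on the pro-$p$ completion}

For a homology cobordism $M$, the maps $m_\pm$ induce isomorphisms on nilpotent quotients and on pro-$p$ completions \cite{Stallings}.
The formula $\widehat\rho(M):=(m_{-,*})^{-1}\circ m_{+,*}$ defines a homomorphism
$$
\widehat\rho:\Hcob\longrightarrow\Aut(\widehat\pi),
$$
whose values fix $\zeta$ and whose restriction to $\mcg$ is the usual faithful action \cite{GL}.
Each group $\pi/\Gamma_k\pi$ embeds into its pro-$p$ completion $\widehat\pi/\Gamma_k\widehat\pi$, and $\widehat\pi$ is the inverse limit of the latter groups.
Hence $\widehat\rho(M)$ preserves $\pi/\Gamma_k\pi$ for each $k$, and the kernel of $\widehat\rho$ is the intersection $\Hcob[\infty]$ of the Johnson filtration.

\subsection{Recognition of mapping classes}

We now prove the criterion announced in the introduction.

\begin{theorem}\label{thm:recognition}
Let $f\in\mcg$ be pseudo-Anosov and let $M\in\Hcob$.
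Then $M$ belongs to $\mcg\cdot\Hcob[\infty]$ if and only if $MfM^{-1}$ does.
\end{theorem}

\begin{proof}
The direct implication holds because $\mcg\cdot\Hcob[\infty]$ is a subgroup.
Conversely, set $\alpha:=\widehat\rho(M)$ and assume that $\alpha f\alpha^{-1}=f'$ in $\Aut(\widehat\pi)$ for some $f'\in\mcg$.
We identify the pro-$p$ completion of $\pi_1(M)$ with $\widehat\pi$ by means of $m_-$.
Then $M$ is a pro-$p$ cobordism with $\pi_-=\pi$ and $\pi_+=\alpha(\pi)$, for which $(f,f')$ is a matched pair.
By Theorem \ref{thm:main}, there is an $h\in\mcg$ such that $\alpha h^{-1}$ is the conjugation by an element of $\widehat\pi$.
This element commutes with $\zeta$, so that it is equal to $\zeta^s$ for some $s\in\Z_p$ by Lemma \ref{lem:centralizer}.

We claim that $s\in\Z$. Let $(a_1,b_1,\dots,a_g,b_g)$ be a standard basis of $\pi$.
Since $\alpha h^{-1}$ preserves $\pi/\Gamma_4\pi$, the commutator $[\zeta^s,a_1]$ belongs to the lattice $\Gamma_3\pi/\Gamma_4\pi$
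of $\Gamma_3\widehat\pi/\Gamma_4\widehat\pi=(\Gamma_3\pi/\Gamma_4\pi)\otimes\Z_p$.
In the notation of the free Lie ring, it is equal to
$$
\pm\, s\sum_{i=1}^g\big[[a_i,b_i],a_1\big].
$$
The monomial $b_1a_1a_1$ has coefficient $-1$ in this sum, which proves the claim.
The conjugation by $\zeta^s$ is therefore induced by a power of the Dehn twist along the boundary.
So $\alpha\in\widehat\rho(\mcg)$, as desired.
\end{proof}

\begin{cor}
Let $f\in\mcg$ be pseudo-Anosov.

\noindent
$(1)$ If $f'\in\mcg$ is conjugate to $f$ in $\Hcob$, then it is conjugate to $f$ in $\mcg$.

\noindent
$(2)$ In the group $\Hcob/\Hcob[\infty]$, the normalizer of any subgroup of $\mcg$ containing $f$ is contained in $\mcg$.
In particular, $f$ has the same centralizer and the same roots in $\Hcob/\Hcob[\infty]$ as in $\mcg$.
\end{cor}

\begin{proof}
Both statements follow from Theorem \ref{thm:recognition} and from the injectivity of the map $\mcg\to\Hcob/\Hcob[\infty]$.
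\end{proof}

\begin{remark}
The $3$-manifold cannot be dispensed with in Theorem \ref{thm:main}.
If a pseudo-Anosov class $f$ belongs to the Torelli group, it generates a closed subgroup $\{f^s:s\in\Z_p\}$ of $\Aut(\widehat\pi)$ isomorphic to $\Z_p$.
These uncountably many automorphisms commute with $f$ and fix $\zeta$, and each of them agrees with a mapping class on any given finite characteristic quotient.
Yet Theorem \ref{thm:recognition} shows that those which are not mapping classes are not induced by any homology cobordism. \hfill $\blacksquare$
\end{remark}

\section{Homology cobordisms of fibered $3$-manifolds}\label{sec:fibered}

By a \emph{fibered $3$-manifold}, we mean a compact oriented $3$-manifold $N$ with a fibration over $S^1$ whose fiber $\Sigma$ is connected.
We denote the monodromy by $f$ and the class of the fibration by $\phi\in H^1(N;\Z)$.
By Thurston's theorem, the interior of $N$ is hyperbolic of finite volume if and only if $\chi(\Sigma)<0$ and $f$ is pseudo-Anosov;
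we then say that $N$ is \emph{hyperbolic}.

\subsection{Cobordisms over the circle}

A \emph{cobordism over the circle} between fibered $3$-manifolds $N_\pm$ is a compact connected oriented $4$-manifold $W$ such that
$$
\partial W=N_+\cup\big(\partial N_+\times[-1,1]\big)\cup(-N_-),
$$
together with a class $\phi\in H^1(W;\Z)$ that restricts to $\phi_\pm$ on $N_\pm$.
The vertical boundary defines a homeomorphism $j:\partial N_+\to\partial N_-$,
and $\phi$ defines an infinite cyclic cover $\widetilde W$, hence homology groups with coefficients in $\F_p[t^{\pm1}]$.

\begin{theorem}\label{thm:fibered}
Let $W$ be a cobordism over the circle between fibered $3$-manifolds $N_\pm$, and assume that $N_+$ is hyperbolic.
Assume also that one of the following conditions holds:
\begin{itemize}
\item[(i)] $H_*(W,N_\pm;\F_p)=0$, and $f_\pm$ acts unipotently on $H_1(\Sigma_\pm;\F_p)$;
\item[(ii)] $H_*(W,N_\pm;\F_p[t^{\pm1}])=0$.
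\end{itemize}
Then there is an orientation-preserving and fiber-preserving homeomorphism $H:N_+\to N_-$ such that $H^*\phi_-=\phi_+$,
and whose restriction to the boundary is isotopic to $j$. In particular, the monodromies $f_+$ and $f_-$ are conjugate.
\end{theorem}

\begin{proof}
We first construct a $3$-dimensional cobordism.
Represent $\phi$ by a map $W\to S^1$ which is the given fibration on $N_\pm$, and which is a fibration on each slice of the vertical boundary.
By topological transversality \cite[Chapter 9]{FQ}, we can assume that the preimage of a point is a compact oriented $3$-manifold
bounded by $\Sigma_+$, $-\Sigma_-$ and vertical annuli.
The component $R$ that contains $\Sigma_+$ also contains $\Sigma_-$. This is clear if there are vertical annuli.
Otherwise, it follows from the fact that $[\Sigma_+]$ is non-zero in $H_2(N_+;\F_p)\simeq H_2(W;\F_p)$; note here that (ii) implies $H_*(W,N_\pm;\F_p)=0$.
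We join the base points by a path in $R$. The group $\pi_1(R)$ maps to the kernel $G$ of $\phi:\pi_1(W)\to\Z$.

Next, we construct a group $\Pi$ with a normal pro-$p$ subgroup $P$, and a homomorphism $\pi_1(W)\to\Pi$ which sends $G$ to $P$,
such that $\pi_\pm\to P$ is a pro-$p$ completion map and $\pi_1(W)/G\to\Pi/P$ is injective.

In case (i), let $\Pi$ be the pro-$p$ completion of $\pi_1(W)$ and let $P$ be the kernel of the map $\Pi\to\Z_p$ induced by $\phi$.
By Stallings' theorem, $\Pi$ is also the pro-$p$ completion of $\pi_1(N_\pm)=\pi_\pm\rtimes\Z$.
The monodromy acts on $H_1(\Sigma_\pm;\F_p)$ with order a power of $p$.
So the same is true of its action on each finite $p$-group $\pi_\pm/\Gamma_k^p\pi_\pm$,
because the automorphisms of a finite $p$-group that are trivial on the Frattini quotient form a $p$-group.
Hence $\Pi=\widehat{\pi}_\pm\rtimes\Z_p$ and $P=\widehat\pi_\pm$.

In case (ii), the inclusions $\Sigma_\pm\to\widetilde W$ are isomorphisms on $H_*(-;\F_p)$.
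By Stallings' theorem, we can take $P:=\varprojlim_kG/\Gamma_k^pG$ and $\Pi:=\varprojlim_k\pi_1(W)/\Gamma_k^pG$.

In both cases, we get a pro-$p$ cobordism $(R,P,\varphi)$, and $\pi_1(N_\pm)$ embeds in $\Pi$.
The monodromies act on $P$ as the conjugations by two elements of $\Pi$ with the same image in $\Pi/P$.
So $(f_+,f_-)$ is matched. Let $h$ and $w\in P$ be given by Theorem \ref{thm:main}.
Since $hf_+$ is isotopic to $f_-h$, the map $h$ extends to an orientation-preserving and fiber-preserving homeomorphism $H:N_+\to N_-$ with $H^*\phi_-=\phi_+$.

It remains to compare $H$ and $j$ when the boundary is non-empty.
For $x\in\pi_1(N_+)$, the elements $H_*(x)$ and $wxw^{-1}$ of $\Pi$ have the same image in $\Pi/P$,
and they act in the same way on the dense subgroup $\pi_-=w\pi_+w^{-1}$ of $P$.
Since $P$ has trivial center, we obtain
\begin{equation}\label{eq:H}
H_*(x)=wxw^{-1}.
\end{equation}
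Let $T$ be a component of $\partial N_+$, let $c\subset T$ be a component of $\partial\Sigma_+$,
and let $c'$ be the component of $\partial\Sigma_-$ to which $c$ is joined in $R$.
We have $H(c)=c'$ by Theorem \ref{thm:main}\,(iii), so that $H(T)=j(T)=:T'$.
We base $T$ on $c$ and $T'$ on $c'$, and we use paths in the fibers $\Sigma_\pm$ to embed $\pi_1(T)$ and $\pi_1(T')$ in $\Pi$.
Each of the two isomorphisms $\pi_1(T)\to\pi_1(T')$ induced by $H$ and by $j$ is then the conjugation by an element of $P$.
For $H$, this follows from \eqref{eq:H}. For $j$, it holds because the two base points are joined by a path which lies in $R$ and in the vertical boundary.
Both isomorphisms send $[c]$ to $[c']$.
By Lemma \ref{lem:centralizer}, they differ by the conjugation by $[c']^s$ for some $s\in\Z_p$, which acts trivially on $\pi_1(T')$.
Thus $H$ and $j$ are homotopic on the torus $T$, hence isotopic.
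\end{proof}

\begin{example}
Let $f_+$ and $f_-$ belong to the Torelli group of a closed surface, with $f_+$ pseudo-Anosov.
A rational homology cobordism is an $\F_p$-homology cobordism for almost all $p$.
So the mapping tori of $f_\pm$ are rationally homology cobordant over the circle if and only if $f_+$ and $f_-$ are conjugate. \hfill $\blacksquare$
\end{example}

\subsection{Concordance of links and braids}

Links are ordered and oriented.
Recall that the one-variable Alexander polynomial of a fibered link is the characteristic polynomial of its homological monodromy.

\begin{cor}\label{cor:links}
Let $L_+$ and $L_-$ be fibered links in $S^3$ whose Alexander polynomials are, up to units, powers of $t-1$ modulo $p$.
Assume that $L_+$ is hyperbolic. If $L_+$ and $L_-$ are concordant, then they are isotopic.
\end{cor}

\begin{proof}
By Alexander duality, the exterior $W$ of a concordance is a homology cobordism between the exteriors of the links.
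The total linking number defines a class $\phi$ that restricts to the two fibration classes.
So condition (i) of Theorem \ref{thm:fibered} holds.
The map $j$ sends oriented meridians to oriented meridians, and so does $H$.
Hence $H$ extends to an orientation-preserving homeomorphism of $S^3$ which maps $L_+$ to $L_-$.
\end{proof}

The Whitehead link and the Borromean rings are the simplest examples to which this applies.
The next corollary provides infinite families. We denote by $\widehat\beta\subset S^1\times D^2\subset S^3$ the closure of a braid $\beta$.

\begin{cor}\label{cor:braids}
Let $\beta_+$ and $\beta_-$ be braids on $n$ strands, with $\beta_+$ pseudo-Anosov. They are conjugate in each of the following cases:
\begin{itemize}
\item[(a)] $\widehat\beta_+$ and $\widehat\beta_-$ are concordant in $S^1\times D^2\times[-1,1]$;
\item[(b)] the permutations of $\beta_\pm$ have order a power of $p$ (for instance, the braids are pure),
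and the unions of $\widehat\beta_\pm$ with the braid axis are concordant in $S^3\times[-1,1]$, the axis corresponding to the axis.
\end{itemize}
\end{cor}

\begin{proof}
The exterior $N_\pm$ of $\widehat\beta_\pm$ in the solid torus is fibered by disks with $n$ holes.
Let $W$ be the exterior of the concordance, and let $\phi$ be the linking number with the axis.

In case (b), the monodromies act on the homology of the fibers by permutation matrices of order a power of $p$, which are unipotent modulo $p$.
So condition (i) of Theorem \ref{thm:fibered} holds.
In case (a), $\widetilde W$ is the exterior of $n$ strips $\R\times[-1,1]$ in the contractible manifold $\R\times D^2\times[-1,1]$.
By excision and the Thom isomorphism, its reduced homology is concentrated in degree $1$, where it is freely generated by the $n$ meridians.
So condition (ii) holds.

In both cases, $j$ preserves the meridians of the closed braids.
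It also preserves the meridian and the longitude of the solid torus: in case (b), these are the boundary of the fiber and the meridian of the axis.
Hence, after an isotopy, $H$ extends to a homeomorphism of $S^1\times D^2$ which is the identity on the boundary and which maps $\widehat\beta_+$ to $\widehat\beta_-$.
Such a homeomorphism is isotopic to the identity.
So the two closed braids are isotopic in the solid torus, and the braids are conjugate \cite[Theorem 2.1]{KT}.
\end{proof}

\subsection{Concordance of knots}

The Alexander polynomial of a knot takes the value $\pm1$ at $t=1$, so that Corollary \ref{cor:links} says nothing about knots.
But condition (ii) of Theorem \ref{thm:fibered} can still be used.

\begin{cor}\label{cor:knots}
Let $K_+$ and $K_-$ be fibered knots in $S^3$ with irreducible Alexander polynomials, and assume that $K_+$ is hyperbolic.
Suppose that they are related by a concordance whose exterior $W$ is such that
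$$
H_1(\partial W;\Q[t^{\pm1}])\longrightarrow H_1(W;\Q[t^{\pm1}])
$$
is surjective. Then $K_+$ and $K_-$ are isotopic.
\end{cor}

\begin{proof}
Let $g_\pm$ be the genus of $K_\pm$. The manifold $\partial\widetilde W$ is homotopy equivalent to the closed surface $\Sigma_+\cup(-\Sigma_-)$.
By \cite{Milnor}, the pair $(\widetilde W,\partial\widetilde W)$ satisfies the Poincar\'e--Lefschetz duality of a compact $3$-manifold with rational coefficients.
So the kernel of the surjection
$$
H_1(\Sigma_+;\Q)\oplus H_1(\Sigma_-;\Q)\longrightarrow H_1(\widetilde W;\Q)
$$
is a Lagrangian submodule, and the target has dimension $g_++g_-$.
Each summand is a simple $\Q[t^{\pm1}]$-module and is not isotropic, so that it meets the kernel trivially.
Therefore $2g_\pm\leq g_++g_-$, and each summand maps isomorphically onto the target.
Besides, $H_i(\widetilde W;\Q)\simeq H^{3-i}(\widetilde W,\partial\widetilde W;\Q)$ vanishes for $i\geq2$, by the surjectivity assumption.
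Thus the finitely generated $\Z[t^{\pm1}]$-modules $H_*(W,N_\pm;\Z[t^{\pm1}])$, where $N_\pm$ is the exterior of $K_\pm$, are annihilated by a non-zero integer.
Condition (ii) of Theorem \ref{thm:fibered} holds for any prime that does not divide this integer, and we conclude as in Corollary \ref{cor:links}.
\end{proof}

The manifold $W$ is also the exterior of a slice disk for $K_+\#(-K_-)$.
Miyazaki \cite{Miyazaki} obtained the conclusion of Corollary \ref{cor:knots} when this disk is homotopy ribbon,
that is, when $\pi_1(\partial W)\to\pi_1(W)$ is surjective.

\subsection{Final remarks}

Some hypothesis on the monodromies or on the cobordism is necessary in Theorem \ref{thm:fibered}:
the knots $8_9$ and $8_{20}$ are fibered, hyperbolic and slice.
We do not know whether the assumption on $W$ can be removed from Corollary \ref{cor:knots}.
The difficulty is that $\widetilde W$ may have more homology than the fibers, and Stallings' theorem then no longer applies.
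For the same reason, we do not know whether Theorem \ref{thm:fibered} remains true for homology cobordisms that do not respect the fibration classes.

The pseudo-Anosov hypothesis is necessary in Theorems \ref{thm:main} and \ref{thm:recognition}, as one sees by taking the identity map.
It may be superfluous in Theorem \ref{thm:fibered} and in Corollary \ref{cor:braids}.
Our proof does not apply to reducible monodromies, since their periodic curves define invariant hypersurfaces.

\appendix

\section{The variety of irreducible characters}\label{sec:appendix}

In this appendix, we deduce Proposition \ref{prop:topology} from known results on vector bundles.
We use the notations of Section \ref{sec:characters}; in particular, $g\geq3$.

\subsection{Low-dimensional homotopy groups}

Choose a complex structure on $S$.
Let $\mathcal N^s$ be the moduli space of stable bundles of rank $2$ with trivial determinant,
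and let $\mathcal{K}^s$ be the moduli space of stable $\SL_2$-Higgs bundles, which is a complex manifold.
We use three facts:
\begin{itemize}
\item[(a)] $X^\circ$ is homeomorphic to $\mathcal K^s$ \cite{Hitchin,Donaldson};
\item[(b)] the cotangent bundle of $\mathcal N^s$ is a Zariski-open subset of $\mathcal K^s$,
whose complement has complex codimension at least $2$ \cite[Theorem II.6]{Faltings};
\item[(c)] $\mathcal N^s$ is simply connected, and $\pi_2(\mathcal N^s)$ is finitely generated of rank one \cite{DU}.
\end{itemize}
By (a) and (b), the spaces $X^\circ$ and $\mathcal N^s$ have the same first and second homotopy groups.
So $X^\circ$ is simply connected, and $H^2(X^\circ;\C)$ is one-dimensional.

A non-constant invertible function would be a dominant morphism $X^\circ\to\C^\times$.
The image of the fundamental group under such a morphism has finite index, and this is impossible here.

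\subsection{The Picard group}

Let $\overline X$ be a smooth projective compactification of $X^\circ$.
It is simply connected since $X^\circ$ is, so that $\Pic(\overline X)$ embeds in $H^2(\overline X;\Z)$.
Its quotient $\Pic(X^\circ)$ is therefore finitely generated.
By the Kummer sequence, $\Pic(X^\circ)/n$ embeds in $H^2(X^\circ;\Z/n\Z)$ for all $n\geq 1$.
It follows that the first Chern class $c_1:\Pic(X^\circ)\to H^2(X^\circ;\Z)$ is injective.
It remains to show that its image vanishes in $H^2(X^\circ;\C)$.

Let $(a_1,b_1,\dots,a_g,b_g)$ be standard generators of $\pi$.
Fix the images of $a_2,b_2,\dots,a_g,b_g$ so that they define an irreducible representation of a closed surface group of genus $g-1$.
Sending $a_1$ to $\operatorname{diag}(x,x^{-1})$ and $b_1$ to $\operatorname{diag}(y,y^{-1})$, we obtain a morphism
$$
\iota:(\C^\times)^2\longrightarrow X^\circ.
$$
Let $\Omega$ be Goldman's closed holomorphic $2$-form on $X^\circ$, which is defined by the cup product and the trace form \cite{Goldman84}.
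The above representations factor through the map that pinches $S$ to the wedge of a torus and a surface of genus $g-1$, and only their restrictions to the torus vary.
Hence
$$
\iota^*\Omega=\pm\,2\,\frac{dx}{x}\wedge\frac{dy}{y},
$$
which is non-zero in cohomology. So $\iota^*$ is injective on the line $H^2(X^\circ;\C)$.
But every algebraic line bundle on $(\C^\times)^2$ is trivial.
Thus $c_1$ takes values in the torsion subgroup of $H^2(X^\circ;\Z)$, which completes the proof of Proposition \ref{prop:topology}. \qed

\end{document}
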